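\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amscd}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{piece}[proposition]{}
\newenvironment{proof}{\noindent{\bf Proof}:}{\vskip 4mm}
\newcommand{\zz}{{\bf Z}}
\newcommand{\Aff}{{\bf A}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\EE}{{\bf E}}
\newcommand{\HH}{{\bf H}}
\newcommand{\DMe}{DM^{\rm eff}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\Spec}{\operatorname{Spec}}
\begin{document}

\begin{center}
{\Large\bf Kato homology of fibrations in homogeneous spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
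\end{center}
\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero, $\ell$ a prime, $m$ a power of
$\ell$, and suppose that $\cd_\ell k\le d$. The Kato homology $KH_*(X,\zz/m)$
of a variety $X$ over $k$ is the homology of the complex \cite{Kato} whose
term of degree $a$ is
$$\bigoplus_{x\in X,\ \dim x=a}H^{d+a}(k(x),\mu_m^{\otimes(d+a-1)}).$$
It measures the difference between motivic and \'etale homology in the last
weight where they can differ. Over finite fields and number fields it is
governed by the theorems of Kerz--Saito \cite{KS} and Jannsen \cite{J}.
Over $\bf C$ it contains the defect of the integral Hodge conjecture for
one-cycles \cite{CTV}.

We consider the question whether $f_*:KH_*(X)\to KH_*(Y)$ is bijective when
$f:X\to Y$ is a morphism of smooth projective varieties with rationally
connected generic fiber. Over $\bf C$ this extends Voisin's question on
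one-cycles on rationally connected varieties \cite{Voi}; see also \cite{T}.
We show that the answer is yes, for every $k$ as above and every base $Y$,
if the generic fiber is birational to a homogeneous space of a connected
linear group with connected stabilizers (\ref{kato}). We do not settle the
question for all rationally connected fibers over $\bf C$. Over general
fields it has a negative answer (\ref{cubic}).

Sections 2 and 3 prove the general statement on which this rests
(\ref{main}). If a connective effective motive $M$ vanishes on all fields of
cohomological dimension at most $1$, then $M(q)$ vanishes on all fields of
cohomological dimension at most $q+1$. The starting point is a theorem of
Kahn and Levine \cite{KL} on an algebra of prime degree over a field. The main
step is the passage to a symbol algebra over an open variety, ramified at
infinity (\ref{symbol}).

Section 4 shows that, on fields of cohomological dimension at most $1$, a
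fibration in homogeneous spaces does not change the birational part of the
motive. The class of morphisms with this property has the two out of three
property and is stable under simplicial colimits, like the $\Delta$-closed
classes of \cite{De}. This reduces the problem to quasi-trivial tori.

Section 5 contains the theorem on Kato homology and two more applications.
Izquierdo and Lucchini Arteche \cite{ILA} proved that norms from the closed
points of a homogeneous space generate $K_q^M(k)$ when $\cd k\le q+1$. For
connected stabilizers we determine the relations as well: on a smooth
projective model $X$ the norm $A_0(X,K^M_q)\to K^M_q(k)$ is bijective, and
the same holds over any base (\ref{zero}). Over $\bf C$ we find that $X$ and
$Y$ have the same defect in the integral Hodge conjecture for one-cycles
(\ref{hodge}). The related problem of reduced norms over global and higher
local fields is studied by Matsukawa \cite{Mat}.

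\section{Negligible motives}

\subsection{Conventions and known results}

All fields have characteristic zero. We fix $\ell$, and motives have
coefficients in $\Lambda=\zz_{(\ell)}$. Smooth schemes are separated and of
finite type. Colimits of motives are homotopy colimits. Until Section 5 there
is no assumption on $\cd_\ell k$.

\begin{piece}\label{dm}\rm
We use the following facts from \cite{MVW}, \cite{Vc}. The category
$\DMe(k)$ is a full localizing subcategory of $DM(k)$. It is generated by
the $M(X)$ with $X$ smooth and projective. For such an $X$, of dimension $n$,
the dual of $M(X)$ is $M(X)(-n)[-2n]$. Objects of the localizing subcategory
$\DMe(k)(1)$ are called {\em $1$-effective}. By the Gysin triangle, a dense
open immersion of smooth schemes has a $1$-effective cone.

An effective motive has homology sheaves $H_i(M)$. They are {\em homotopy
sheaves}, that is, homotopy invariant Nisnevich sheaves with transfers. Such a
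sheaf injects into its generic stalks. We call $M$ {\em connective} if it is
effective and $H_i(M)=0$ for $i<0$. Tensor products of connective motives are
connective, and $\Lambda(1)[1]$ is connective. The functor
$\underline{Hom}(\Lambda(1)[1],-)$ on $\DMe(k)$ is $t$-exact; on sheaves it is
the contraction $G\mapsto G_{-1}$.

For a field extension $E/k$ put
$$M(q)(E)=R\,Hom_{DM(E)}(\Lambda,M_E(q)).$$
If $M$ is effective, $H_i(M(E))$ is the stalk $H_i(M)(E)$. If $M$ is
connective and $q\ge-1$, the complex $M(q)[q](E)$ has no homology in negative
degrees.
\end{piece}

\begin{piece}\label{six}\rm
We also use the categories $DM(X)$ of \cite{CD}. They have the six operations,
with localization, purity and continuity. Let $X$ be smooth over a field,
${\cal M}\in DM(X)$, and $y\in X$ a point of codimension $e$. We write
$R\Gamma_y({\cal M})$ for the cohomology of $\Spec{\cal O}_{X,y}$ with support
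in $y$. It can be computed on the henselization. The coniveau spectral sequence
shows that $R\Gamma(X,{\cal M})=0$ if all $R\Gamma_y({\cal M})$ vanish. If
$\cal M$ lies in the localizing subcategory generated by the dualizable
objects, purity gives
$$R\Gamma_y({\cal M})={\cal M}_y(-e)[-2e](\kappa(y)).$$
This applies to motives pulled back from the base field, and to colimits of
motives of smooth projective $X$-schemes.
\end{piece}

\begin{piece}\label{et}\rm
Let $\alpha^*$ be the functor to \'etale motives \cite{CDet}. It is monoidal,
and it is an equivalence with rational coefficients. Put
$$\EE=R\alpha_*(\zz/m),\qquad \HH=\cone(\zz/m\to\EE).$$
The norm residue theorem \cite{Vbk}, in the form conjectured by Beilinson and
Lichtenbaum, says that for every field $F$ and every $w$
$$\HH(w)(F)=\tau^{>w}R\Gamma_{et}(F,\mu_m^{\otimes w}).$$
Over a field of finite $\ell$-cohomological dimension one has
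$M\otimes\EE=R\alpha_*\alpha^*(M/m)$. Indeed, this holds for dualizable $M$,
and both sides commute with sums.
\end{piece}

Let $D$ be a central division algebra of degree $\ell$ over a field $F$. Let
$\zz_D\subset\zz$ be the homotopy sheaf whose value on an extension $E$ is
${\rm ind}(D_E)\zz$, and put $\zz_D(q)=\zz_D\otimes\zz(q)$. The following is
part of \cite[Theorem 2]{KL}. The Beilinson--Lichtenbaum conjecture assumed
there is now known by \cite{Vbk}.

\begin{theorem}[Kahn--Levine]\label{kl}
For $q\ge0$ the map $H^i(F,\zz_D(q))\to H^i(F,\zz(q))$ is bijective for $i<q$,
and there is an exact sequence
$$0\to H^q(F,\zz_D(q))\to H^q(F,\zz(q))\to
H^{q+2}_{et}(F,\mu_\ell^{\otimes(q+1)}).$$
\end{theorem}

\subsection{Definition and first properties}

\begin{definition}
A motive $M\in\DMe(k)$ is negligible if $M(q)(E)=0$ for every extension $E/k$
and every $q\ge-1$ such that $\cd_\ell E\le q+1$.
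\end{definition}

Negligible motives form a localizing subcategory. A negligible motive vanishes
on the fields with $\cd_\ell\le1$ (take $q=0$). If $k'/k$ is finite of degree
prime to $\ell$ and $M_{k'}$ is negligible, transfers show that $M$ is
negligible. To prove that a motive is negligible we may therefore assume
$\mu_\ell\subset k$.

We will often use the inequality
$\cd_\ell E'\le\cd_\ell E+{\rm trdeg}(E'/E)$.

\begin{lemma}\label{ideal}
If $M$ is negligible and $M'$ is effective, then $M\otimes M'$ is negligible.
\end{lemma}
\begin{proof}
We may take $M'=M(X)$ with $X$ smooth projective of dimension $n$. Then
$(M\otimes M')(q)(E)=R\Gamma(X_E,M(q+n))[2n]$. By \ref{six} a point $x$ of
dimension $a$ contributes a shift of $M(q+a)(E(x))$. This is zero, since
$\cd_\ell E(x)\le q+a+1$.
\end{proof}

\begin{lemma}\label{H}
Suppose that $\cd_\ell k\le d$.
\begin{enumerate}
\item If $M$ is effective and $q\ge d$, then $(M\otimes\HH)(q)(k)=0$.
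\item For $X$ smooth and projective there are isomorphisms, compatible with
push-forward,
$$KH_a(X,\zz/m)\cong H_{a-d}\big((M(X)\otimes\HH)(d-1)(k)\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we may also take $M=M(X)$ with $X$ smooth and projective. A point $x$
of dimension $a$ contributes to $(M(X)\otimes\HH)(q)(k)$ the complex
$$\big(\tau^{>q+a}R\Gamma_{et}(k(x),\mu_m^{\otimes(q+a)})\big)[2a].$$
For $q\ge d$ it is zero. For $q=d-1$ it is the single group
$H^{d+a}(k(x),\mu_m^{\otimes(d+a-1)})$, placed in homological degree $a-d$.
The first page of the spectral sequence is then the Kato complex. As $X$ is
proper, this is the niveau spectral sequence of the Borel--Moore theory defined
by $\HH$, so it is covariant for proper maps. For the identification of its
differentials with residues, and of its push-forwards with corestrictions, see
\cite{Deg}.
\end{proof}

\begin{lemma}\label{etale}
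Let $M$ be effective.
\begin{enumerate}
\item If $M$ vanishes on all algebraically closed fields, then $\alpha^*M=0$.
\item If $\alpha^*M=0$, then $M(1)$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A section of $H_i(M)$ over a field dies in a finite extension, so
$H_i(M)$ is torsion. By Suslin's rigidity theorem \cite[7.20]{MVW} its \'etale
sheafification is locally constant. It is therefore zero.

(2) Let $\cd_\ell E\le q+1$ and take $m=\ell$. We have $M_E\otimes\EE=0$. By
\ref{H}(1) over $E$ it follows that $(M/\ell)(q+1)(E)=0$. Since also
$M\otimes{\bf Q}=0$, we get $M(q+1)(E)=0$.
\end{proof}

\subsection{Severi--Brauer varieties of prime degree}

For a smooth morphism $V\to U$ of smooth $k$-schemes let $\check C(V/U)$ be
its \v Cech nerve. Its term of degree $i$ is the $(i+1)$-fold fiber product
$V^{[i]}$. We put
$$N(V/U)=\cone\big(M(\check C(V/U))\to M(U)\big).$$
This motive is connective, and its $H_0$ is the cokernel of
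$H_0M(V)\to H_0M(U)$. It is zero if $V\to U$ has a section. If $V\to U$ is
surjective it has sections \'etale locally, and hence $\alpha^*N(V/U)=0$.

\begin{proposition}\label{field}
If $P$ is the Severi--Brauer variety of an algebra $D$ of degree $\ell$ over
$k$, then $N=N(P/\Spec k)$ is negligible.
\end{proposition}
\begin{proof}
Let $C=\cone(M(P)\to\Lambda)$. The degrees of zero-cycles on $P_E$ are the
multiples of ${\rm ind}(D_E)$, so $H_0(C)=\zz/\zz_D$. This sheaf is negligible.
Indeed, let $\cd_\ell E\le q+1$. If $D_E$ is split, the sheaf is zero over
$E$. Otherwise $q\ge1$ and \ref{kl} applies over $E$. The last group of its
exact sequence is zero, and both $\zz_D(q)$ and $\zz(q)$ have no cohomology
over $E$ in degrees $>q$.

Let $C'=\tau_{\ge1}C$. Since $P\times P\to P$ has a section,
$N\otimes M(P)=0$, so that $N\cong N\otimes C$. By \ref{ideal} the map
$$N\otimes C'^{\otimes(j+1)}\to N\otimes C'^{\otimes j}\otimes C
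\cong N\otimes C'^{\otimes j}$$
has a negligible cone. Hence, if $\cd_\ell E\le q+1$, the complex $N(q)[q](E)$
is isomorphic to $(N\otimes C'^{\otimes j})(q)[q](E)$ for every $j$. The latter
has no homology in degrees $<j$. So $N(q)(E)=0$.
\end{proof}

\section{The vanishing theorem}

\subsection{Statement}

\begin{theorem}\label{main}
Let $M\in\DMe(k)$ be connective. If $M(\Omega)=0$ for every extension
$\Omega/k$ of cohomological dimension at most $1$, then $M$ is negligible.
\end{theorem}

The proof is completed in Section \ref{end}.

\begin{remark}\rm
The range $\cd_\ell E\le q+1$ cannot be enlarged. Take $\ell=2$, a conic $P$
without rational points over ${\bf Q}_2$, and $M=N(P/\Spec{\bf Q}_2)$. Then
$H_0M({\bf Q}_2)=\zz/2$. Residues show that $M(q)$ does not vanish on
${\bf Q}_2(t_1,\dots,t_q)$, which has cohomological dimension $q+2$.
\end{remark}

\subsection{Symbol algebras over a smooth base}

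In this subsection all fields contain $\mu_\ell$.

\begin{proposition}\label{symbol}
Let $U$ be smooth over $k$, let $a,b\in{\cal O}(U)^*$, and let $P\to U$ be the
Severi--Brauer scheme of the symbol algebra $(a,b)$ of degree $\ell$. Then
$N(P/U)$ is negligible.
\end{proposition}

Write ${\cal N}\in DM(U)$ for the cone of $M_U(\check C(P/U))\to\Lambda$. Its
formation commutes with base change. Since $U$ need not be proper, the fibers
of $\cal N$ do not suffice to control $N(P/U)$. We need two lemmas about the
boundary. The first is a form of Springer's contraction argument \cite{Sp}.

\begin{lemma}\label{contract}
Let $F$ be a field, $c\ge1$, and $j:U=\Gm^c\to X=\Aff^c_F$ the inclusion.
Suppose that $a$ and $b$ are Laurent monomials with coefficients in $F^*$.
Then $R\Gamma(X,j_!{\cal N}(w))=0$ for every $w$.
\end{lemma}
\begin{proof}
Put ${\cal M}=j_!{\cal N}(w)$. Let $pr:\Aff^1\times X\to X$ be the projection,
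and define $h:\Aff^1\times X\to X$ by
$$h(\lambda,t)=(\lambda^\ell t_1,t_2,\dots,t_c).$$
Then $h^{-1}(U)=\Gm\times U$, so $h^*{\cal M}$ is extended by zero from
$\Gm\times U$. On this open set $h^*a/pr^*a$ and $h^*b/pr^*b$ are powers of
$\lambda^\ell$. Rescaling the generators of the symbol algebra by powers of
$\lambda$ gives there an isomorphism $h^*{\cal N}\cong pr^*{\cal N}$, which is
the identity at $\lambda=1$. By adjunction it extends to a map
$\varphi:h^*{\cal M}\to pr^*{\cal M}$ on $\Aff^1\times X$.

Let $s\in H^*(X,{\cal M})$. The class
$\varphi(h^*s)\in H^*(\Aff^1\times X,pr^*{\cal M})$ restricts to $s$ at
$\lambda=1$. It restricts to $0$ at $\lambda=0$, where $h^*{\cal M}$ vanishes.
By homotopy invariance $s=0$.
\end{proof}

\begin{lemma}\label{local}
Let $X$ be smooth over a field, $j:U\to X$ the complement of a strict normal
crossings divisor, and $a,b\in{\cal O}(U)^*$. Let $y\in X$ be a point of
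codimension $e$. If $\cd_\ell\kappa(y)+e\le w+1$, then
$R\Gamma_y(j_!{\cal N}(w))=0$.
\end{lemma}
\begin{proof}
Put $\kappa=\kappa(y)$. We use induction on the number $c$ of components of
the divisor through $y$, for all base fields at once.

If $c=0$, then by \ref{six} the complex is a shift of
$N(P_y/\Spec\kappa)(w-e)(\kappa)$. It vanishes by \ref{field}.

Let $c\ge1$. The ring ${\cal O}^h_{X,y}$ is isomorphic to the henselization of
$\Aff^e_\kappa$ at the origin, in such a way that the divisor is
$t_1\cdots t_c=0$. Each of $a,b$ is the product of an element of $\kappa^*$, a
Laurent monomial in $t_1,\dots,t_c$, and a unit congruent to $1$. The last
factor is an $\ell$-th power, and removing it does not change the algebra. So
we may assume that $X=\Aff^e_\kappa$, that $y$ is the origin, and that $a,b$
are monomials in $t_1,\dots,t_c$.

Now $j_!{\cal N}$ is pulled back from $\Aff^c_\kappa$. Purity for the zero
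section of $\Aff^e\to\Aff^c$ allows us to replace $(e,w)$ by $(c,w-e+c)$. This
preserves the hypothesis, so we may assume $e=c$. By \ref{contract},
$$R\Gamma_y(j_!{\cal N}(w))=R\Gamma(\Aff^c_\kappa-\{0\},j_!{\cal N}(w))[-1].$$
A point $z\ne0$ of $\Aff^c_\kappa$ lies on fewer than $c$ coordinate
hyperplanes. If $e'$ is its codimension, then
$\cd_\ell\kappa(z)+e'\le\cd_\ell\kappa+c\le w+1$. So the local cohomology at
$z$ vanishes by induction, and the right-hand side is zero.
\end{proof}

\noindent{\bf Proof of \ref{symbol}}:
After extending scalars we must show that $N(P/U)(q)(k)=0$ when
$\cd_\ell k\le q+1$. We may assume $U$ connected, of dimension $n$. Choose a
smooth compactification $j:U\to X$ with strict normal crossings boundary. For
$p:U\to\Spec k$ one has $N(P/U)=p_\#{\cal N}=p_!{\cal N}(n)[2n]$. Hence
$$N(P/U)(q)(k)=R\Gamma(X,j_!{\cal N}(q+n))[2n].$$
A point $y\in X$ of codimension $e$ satisfies
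$\cd_\ell\kappa(y)+e\le q+n+1$, and \ref{local} applies.

\subsection{Descent}

Let $K$ be a field containing $\mu_\ell$. A {\em tower of length $r$} over $K$
is a chain $K=K_0\subset\dots\subset K_r$ in which each step is of one of two
kinds:
\begin{description}
\item[a.] a finite extension of degree prime to $\ell$;
\item[b.] the function field of the Severi--Brauer variety of a symbol algebra
of degree $\ell$.
\end{description}
For any extension $K'/K$, the field $K_r$ embeds over $K$ in a tower of length
$r$ over $K'$. For a step of the first kind one takes a factor of the tensor
product whose degree is prime to $\ell$.

The next lemma is the usual construction of Merkurjev \cite{Mer}.

\begin{lemma}\label{hull}
There is an extension $\Omega/K$ of cohomological dimension at most $1$ in
which every finitely generated subextension is contained in a tower over $K$.
\end{lemma}
\begin{proof}
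Apply the following two operations alternately, and let $\Omega$ be the union.
The first passes to the fixed field of a Sylow $\ell$-subgroup of the absolute
Galois group. The second takes the free composite of the function fields of the
Severi--Brauer varieties of all symbol algebras. Finite extensions and symbol
algebras are defined over finitely generated subfields, so both operations
preserve the last property in the statement.

The absolute Galois group of $\Omega$ is a pro-$\ell$ group, and all symbol
algebras over $\Omega$ are split. By the Merkurjev--Suslin theorem \cite{MS},
$H^2(\Omega,\zz/\ell)=0$. Hence $\cd\Omega\le1$.
\end{proof}

\begin{proposition}\label{tower}
Suppose that $\mu_\ell\subset k$. Let $U$ be smooth and connected, and let
$V\to U$ be smooth and surjective. If the generic fiber has a point over a tower
over $k(U)$, then $N(V/U)$ is negligible.
\end{proposition}
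\begin{proof}
We are free to replace $U$ by a dense open subset $U^\circ$. Indeed, the
inverse image of $U^\circ$ is dense in each $V^{[i]}$, so the cone of
$N(V_{U^\circ}/U^\circ)\to N(V/U)$ is $1$-effective. It is also killed by
$\alpha^*$. By \ref{etale}(2) it is negligible.

We use induction on the length $r$ of the tower. If $r=0$ we may assume that
$V\to U$ has a section, and then $N(V/U)=0$. Let $r>0$.

Suppose that the first step is of kind (a). After shrinking $U$ it is given by
a finite \'etale $U'\to U$ of degree prime to $\ell$. The transfer makes
$N(V/U)$ a direct summand of $N(V_{U'}/U')$, which is negligible by induction.

Suppose that it is of kind (b). After shrinking $U$ it is given by $P\to U$ as
in \ref{symbol}. Consider the square
$$
\begin{CD}
\check C(V/U)\times_U\check C(P/U) @>>> \check C(P/U)\\
@VVV @VVV\\
\check C(V/U) @>>> U.
\end{CD}
$$
On motives, the cone of the right map is $N(P/U)$. The cone of the left map is
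a colimit of the $N(P\times_UV^{[i]}/V^{[i]})$. Both are negligible by
\ref{symbol}. The cone of the top map is a colimit of the
$N(V\times_UP^{[i]}/P^{[i]})$. These are negligible by induction, because
$k(P^{[i]})$ contains $k(P)$. So the bottom map has a negligible cone too.
\end{proof}

We call $V\to U$ a {\em cover} if it is smooth and surjective, and if each
generic fiber has a point over every extension of cohomological dimension at
most $1$. Covers are stable under smooth base change. Adjoining $\mu_\ell$ and
combining \ref{hull} with \ref{tower}, we obtain:

\begin{cor}\label{cover}
If $V\to U$ is a cover, then $N(V/U)$ is negligible.
\end{cor}

\subsection{End of the proof of \ref{main}}\label{end}

We may assume $\mu_\ell\subset k$. Let $\cal V$ be the class of connective
motives which vanish on all fields of cohomological dimension at most $1$. If
$M\in{\cal V}$, then $H_0(M)$ and $(\tau_{\ge1}M)[-1]$ are in $\cal V$.

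\begin{lemma}\label{resolve}
Every homotopy sheaf $G\in{\cal V}$ sits in a triangle $N'\to N\to G$ with $N$
negligible and $N'\in{\cal V}$.
\end{lemma}
\begin{proof}
Let $K/k$ be finitely generated and let $s\in G(K)$. By \ref{hull}, $s$ dies
over a tower $K_r$. Choose a smooth surjective model $V\to U$ of $K_r/K$ such
that $s$ extends to $U$. Its pull-back to $V$ is zero. So $s$ defines a map
$$N(V/U)\to H_0N(V/U)\to G,$$
whose image on $K$ contains $s$. Let $N\to G$ be the sum of these maps over a
set of representatives of the pairs $(K,s)$. By \ref{tower}, $N$ is negligible;
in particular $N\in{\cal V}$. The map $H_0(N)\to G$ is surjective on all
finitely generated fields, hence surjective. So its fiber $N'$, taken in
$\DMe(k)$ for the map $N\to G$, is connective and lies in $\cal V$.
\end{proof}

Fix $E$ and $q\ge-1$ with $\cd_\ell E\le q+1$, and put $\Phi(M)=M(q)[q](E)$. We
show by induction on $n$ that $H_n\Phi(M)=0$ for all $M\in{\cal V}$. For $n<0$
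this is \ref{dm}. Assume it for $n-1$. Then $H_n\Phi(\tau_{\ge1}M)=0$. Applying
\ref{resolve} to $G=H_0(M)$ we also get $H_n\Phi(G)=H_{n-1}\Phi(N')=0$. Hence
$H_n\Phi(M)=0$, and \ref{main} follows.

\section{Fibrations in homogeneous spaces}

\subsection{The class of $b$-equivalences}

The birational part of an effective motive is defined as in \cite{HK}:
$$\nu M=\cone\big(\underline{Hom}(\Lambda(1),M)(1)\to M\big).$$
The functor $\nu$ commutes with colimits. It kills $1$-effective motives by
cancellation, and it preserves connective motives by \ref{dm}.

\begin{lemma}\label{nu}
If $M$ is negligible, so is $\nu M$.
\end{lemma}
\begin{proof}
The value of $\underline{Hom}(\Lambda(1),M)$ on an algebraically closed field
$E$ is $M(-1)(E)=0$. By \ref{etale}, the motive
$\underline{Hom}(\Lambda(1),M)(1)$ is negligible.
\end{proof}

\begin{definition}
A morphism $g$ of smooth $k$-schemes, or of simplicial smooth $k$-schemes, is a
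$b$-equivalence if $\nu\cone(M(g))$ is negligible.
\end{definition}

This class has the two out of three property, and a morphism of simplicial
schemes which is termwise in it is in it. It contains dense open immersions and
projections of vector bundles. By \ref{cover} and \ref{nu} it contains
$\check C(V/U)\to U$ for every cover $V\to U$.

Let $K/k$ be finitely generated, and let $Z$ be a smooth geometrically connected
variety over $K$. Spread $Z$ out to a smooth morphism $V\to U$ of smooth
$k$-varieties with $k(U)=K$. Whether this morphism is a $b$-equivalence depends
only on the birational class of $Z$ over $K$. We say that $Z$ is
{\em $b$-trivial} if it is one, and if the same holds for $Z_{K'}$ for every
finitely generated $K'/K$.

\begin{lemma}\label{locality}
Let $Z'$ be a smooth $K$-variety which has a point over every extension of
cohomological dimension at most $1$. Suppose that $Z_{K'}$ is $b$-trivial for
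every finitely generated $K'/K$ with $Z'(K')\ne\emptyset$. Then $Z$ is
$b$-trivial.
\end{lemma}
\begin{proof}
The hypotheses are stable under extension of $K$. Spread $Z$ and $Z'$ out to
$V\to U$ and to a cover $V'\to U$. The morphism
$V\times_U\check C(V'/U)\to\check C(V'/U)$ is termwise a $b$-equivalence. The
augmentations of its source to $V$ and of its target to $U$ are
$b$-equivalences. Hence so is $V\to U$.
\end{proof}

\subsection{Tori, groups and homogeneous spaces}

By theorems of Steinberg and Springer, a homogeneous space of a connected linear
group over a perfect field of cohomological dimension at most $1$ has a rational
point \cite[III.2.3, III.2.4]{Se}. Any such space can therefore play the role of
$Z'$ in \ref{locality}.

\begin{proposition}\label{torus}
Tori are $b$-trivial.
\end{proposition}
\begin{proof}
For a torus $T$ over a smooth connected $U$ put
$$C(T)=\nu\cone(M(U)\to M(T)),$$
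the map being the unit section. This motive is connective and does not change
when $U$ is shrunk. By \ref{main} it suffices to show that $C(T)(\Omega)=0$ for
each $\Omega/k$ with $\cd\Omega\le1$. We prove that $H_n(C(T)(\Omega))=0$ by
induction on $n$, for all $U$ and $T$ at once. For $n<0$ it is clear.

After shrinking $U$, choose an exact sequence of tori $1\to S\to Q\to T\to1$
with $Q$ quasi-trivial. It comes from a surjection of a permutation lattice onto
the cocharacter lattice of $T$. As $Q$ is a dense open subset of a vector bundle
over $U$, one has $C(Q)=0$. The morphism $Q\to T$ is an $S$-torsor, hence a
cover. The terms of its \v Cech nerve are the tori $Q\times_US^i$, and the
simplicial maps respect the unit sections. By \ref{cover} and \ref{nu} there is
therefore a first quadrant spectral sequence
$$E^1_{ij}=H_j\big(C(Q\times_US^i)(\Omega)\big)\Rightarrow
H_{i+j}(C(T)(\Omega)).$$
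Its terms vanish for $i=0$, and by induction for $j<n$. So all terms of total
degree $n$ vanish.
\end{proof}

\begin{theorem}\label{homog}
Let $K/k$ be finitely generated. A homogeneous space $Z$ of a connected linear
$K$-group $G$, with connected geometric stabilizers, is $b$-trivial.
\end{theorem}
\begin{proof}
{\bf (a)} Let $Z=G$, and suppose that $G$ has a Borel subgroup over $K$. By the
Bruhat decomposition $G$ is birational to the product of a torus and an affine
space, and \ref{torus} applies.

{\bf (b)} For $Z=G$ in general, apply \ref{locality} with $Z'$ the variety of
Borel subgroups.

{\bf (c)} If $Z$ is a $G$-torsor, apply \ref{locality} with $Z'=Z$, and use (b).

{\bf (d)} In general, \ref{locality} with $Z'=Z$ reduces us to $Z=G/H$ with $H$
connected. Spread $G\to G/H\to\Spec K$ out over a model of $K$. The generic
fiber of the first morphism is an $H$-torsor, so this morphism is a
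$b$-equivalence by (c). The composite is a $b$-equivalence by (b). Hence so is
the second morphism.
\end{proof}

\section{Three applications}

A {\em homogeneous fibration} is a surjective morphism $f:X\to Y$ of smooth
connected projective $k$-varieties whose generic fiber is birational to a
homogeneous space as in \ref{homog}. By that theorem $f$ is a $b$-equivalence,
for every $\ell$. No condition is imposed on the other fibers.

\subsection{Kato homology}

\begin{theorem}\label{kato}
Let $k$ be a field of characteristic zero with $\cd_\ell k\le d$, let $m$ be a
power of $\ell$, and let $f:X\to Y$ be a homogeneous fibration over $k$. Then
$$f_*:KH_a(X,\zz/m)\to KH_a(Y,\zz/m)$$
is an isomorphism for every $a$.
\end{theorem}
\begin{proof}
Put $\Psi(M)=(M\otimes\HH)(d-1)(k)$ and $C=\cone(M(f))$. By \ref{H}(2) we must
show that $\Psi(C)=0$. By \ref{H}(1) the functor $\Psi$ kills $1$-effective
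motives, so $\Psi(C)=\Psi(\nu C)$. Since $\nu C$ is negligible,
$(\nu C/m)(d-1)(k)=0$. It also vanishes on algebraically closed fields, so
$\nu C\otimes\EE=0$ by \ref{etale}(1) and \ref{et}. The triangle defining $\HH$
now gives $\Psi(\nu C)=0$.
\end{proof}

Taking $Y=\Spec k$ we obtain:

\begin{cor}
Let $\cd_\ell k\le d$, and let $X$ be a smooth projective model of a homogeneous
space as in \ref{homog} over $k$. Then $KH_a(X,\zz/m)=0$ for all $a>0$. In
particular, if $n=\dim X>0$, a class in
$H^{d+n}(k(X),\mu_m^{\otimes(d+n-1)})$ is determined by its residues along the
divisors of $X$.
\end{cor}

\begin{remark}\label{cubic}\rm
This fails for geometrically rational varieties. Colliot-Th\'el\`ene and Madore
\cite{CTM} construct a field $k$ of characteristic zero and cohomological
dimension $1$, and a smooth cubic surface $X$ over it with no zero-cycle of
degree $1$. For $d=1$ the niveau spectral sequence identifies $KH_1(X,\zz/3)$
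with the cokernel of the cycle map
$CH_0(X)\to H^4_{et}(X,\mu_3^{\otimes2})=\zz/3$. This map is the degree modulo
$3$, so $KH_1(X,\zz/3)\ne0$.
\end{remark}

\subsection{Zero-cycles with coefficients in Milnor $K$-theory}

For $q\ge0$ let $A_0(X,K_q^M)$ be the cokernel of the residue map
$$\bigoplus_{\dim x=1}K^M_{q+1}(k(x))\to\bigoplus_{\dim x=0}K^M_q(k(x)).$$

\begin{theorem}\label{zero}
Let $q\ge0$ and $\cd_\ell k\le q+1$. Let $f:X\to Y$ be a morphism of smooth
projective varieties such that
$$f_*:CH_0(X_\Omega)\otimes\Lambda\to CH_0(Y_\Omega)\otimes\Lambda$$
is bijective for all $\Omega/k$ with $\cd\Omega\le1$. Then
$$f_*:A_0(X,K^M_q)\otimes\Lambda\to A_0(Y,K^M_q)\otimes\Lambda$$
is bijective. The hypothesis holds for every homogeneous fibration.
\end{theorem}
\begin{proof}
Put $\Phi(M)=M(q)[q](k)$. Duality and the coniveau spectral sequence give
$$H_0\Phi(M(X))=A_0(X,K^M_q)\otimes\Lambda,\qquad
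H_0M(X)(E)=CH_0(X_E)\otimes\Lambda.$$
For connective $M$ one has $H_0\Phi(M)=H_0\Phi(H_0M)$ by \ref{dm}. The kernel and
the cokernel of $H_0M(X)\to H_0M(Y)$ are negligible by \ref{main}, so $\Phi$
kills them. This proves the first assertion.

Since $CH_0(X_{E(t)})=CH_0(X_E)$ for all $E$, the contraction of $H_0M(X)$ is
zero. It follows that $H_0(\nu M(X))=H_0M(X)$, and likewise for $Y$. A
$b$-equivalence induces a quasi-isomorphism
$(\nu M(X))(\Omega)\to(\nu M(Y))(\Omega)$, and so it satisfies the hypothesis.
\end{proof}

\begin{example}\rm
Suppose that $\cd k\le2$; for instance $k$ may be $p$-adic, a totally imaginary
number field, or the function field of a complex surface. Let $X$ be a smooth
projective model of a homogeneous space as in \ref{homog}. Letting $\ell$ vary,
we find that the norm $A_0(X,K_1^M)\to k^*$ is an isomorphism.
\end{example}

\subsection{One-cycles on complex varieties}

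For $X$ smooth and projective over $\bf C$, let $B(X)$ be the quotient of
$H_2(X({\bf C}),\zz)$ by the subgroup generated by the classes of curves. The
rational Hodge conjecture holds for one-cycles, by the Lefschetz theorems. The
torsion subgroup of $B(X)$ is therefore the group of integral Hodge classes
modulo algebraic classes.

\begin{theorem}\label{hodge}
A homogeneous fibration $f:X\to Y$ over $\bf C$ induces an isomorphism
$B(X)\to B(Y)$. In particular, the integral Hodge conjecture for one-cycles
holds for $X$ if and only if it holds for $Y$.
\end{theorem}
\begin{proof}
Take $d=0$. The niveau spectral sequence
$$E^1_{ab}=\bigoplus_{\dim x=a}H^{a-b}({\bf C}(x),\zz/m)\Rightarrow
H_{a+b}(X({\bf C}),\zz/m)$$
lies in the region $0\le b\le a$, and its row $b=0$ is the Kato complex. It gives
an exact sequence, functorial in $X$,
$$CH_1(X)/m\to H_2(X({\bf C}),\zz/m)\to KH_2(X,\zz/m)\to0.$$
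The homology groups are finite. Passing to the limit over the powers $m$ of
$\ell$, we get
$$B(X)\otimes\zz_\ell=\varprojlim KH_2(X,\zz/m).$$
By \ref{kato} the map $B(X)\to B(Y)$ of finitely generated groups becomes
bijective after tensoring with $\zz_\ell$, for every $\ell$. So it is bijective.
\end{proof}

\begin{example}\rm
Let $W$ be a generically free representation of a connected complex linear
group $G$, and let $Y$ be a smooth projective model of ${\bf C}(W)^G$. Choose a
smooth projective model $X$ of $W$ which maps to $Y$. Both $X\to Y$ and
$X\to\Spec{\bf C}$ are homogeneous fibrations. Hence $KH_a(Y,\zz/m)=0$ for all
$a>0$, and $H_2(Y({\bf C}),\zz)$ is generated by classes of curves. No
information on the stable rationality of $Y$ is needed.
\end{example}

\end{document}
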